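\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}

\title{On the spectral radius of non-self-adjoint polynomials\\
in independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be an arbitrary non-commutative polynomial with matrix coefficients,
evaluated either in independent $N\times N$ Wigner and i.i.d.\ matrices or in
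independent Haar unitary matrices. We prove that each boundary point of the
spectrum of its free limit lies within $N^{-\kappa}$ of an eigenvalue, for some
$\kappa>0$, with probability tending to one. Together with the upper bounds
given by strong convergence, this shows that the spectral radius converges, at
a polynomial rate, to that of the free limit. No normality is assumed, and the
matrix entries may be discrete.
\end{abstract}

\section{Introduction}

Voiculescu \cite{V} discovered that large independent random matrices behave
like free operators. Haagerup and Thorbj{\o}rnsen \cite{HT} showed that this
extends from traces of polynomials to their norms, a property now called strong
convergence. For a self-adjoint polynomial, strong convergence locates the
extreme eigenvalues. For a general polynomial, it bounds them from one side
only. This paper supplies the bound from the other side.

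We consider two models of $N\times N$ random matrices $X=(X_1,\dots,X_d)$.

\medskip\noindent
{\bf (W)} The $X_i$ are Hermitian, and
$$(X_i)_{uv}=N^{-1/2}\epsilon_i\,\xi^i_{uv},\qquad 1\le u\le v\le N,$$
where $\epsilon_i\in\{1,\ii\}$ and the vectors
$\xi_{uv}=(\xi^i_{uv})_i\in\R^d$ are independent and centered, with all moments
finite. The vectors with $u<v$ have a common law with identity covariance.
Those with $u=v$ have a common law, and $\xi^i_{uu}=0$ if $\epsilon_i=\ii$.
Neither law depends on $N$. The limit $x=(x_1,\dots,x_d)$ is a free
semicircular family.

\smallskip\noindent
{\bf (U)} The $X_i$ are independent Haar unitary matrices. The limit $x$ is a
family of free Haar unitaries.

\medskip
Splitting a matrix into real and imaginary, symmetric and antisymmetric parts
shows that linear combinations in model (W) cover independent real Wigner
matrices, complex Wigner matrices with uncorrelated nondegenerate real and
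imaginary parts, and real or complex matrices with centered i.i.d.\ entries,
together with their adjoints.

Let $\tau$ be the trace on the $C^*$-algebra generated by $x$; it is faithful.
Fix a polynomial $P$ in the variables and their adjoints, with coefficients in
$M_m(\C)$, and put
$$\Sigma_N=\spec P(X),\qquad \Sigma=\spec P(x).$$
We write $\rho$ for the spectral radius. The phrase ``with high probability''
means with probability tending to one as $N\to\infty$.

Strong convergence \cite{HT,An,CM,BvH} implies that any fixed neighborhood of
$\Sigma$ contains $\Sigma_N$ with high probability. In particular
$\rho(P(X))\le\rho(P(x))+o(1)$. Our main result says that the eigenvalues do
reach the boundary of $\Sigma$.

\begin{theo}\label{main}
In models {\rm(W)} and {\rm(U)}, for every polynomial $P$ and every
$\lambda\in\partial\Sigma$ there is $\kappa>0$ such that, with high probability,
$$\dist(\lambda,\Sigma_N)\le N^{-\kappa}.$$
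\end{theo}

Taking for $\lambda$ a point of largest modulus, and using a quantitative form
of the upper bound, we get a two-sided estimate.

\begin{theo}\label{radius}
In models {\rm(W)} and {\rm(U)}, for every polynomial $P$ there is $\kappa>0$
such that, with high probability,
$$\big|\rho(P(X))-\rho(P(x))\big|\le N^{-\kappa}.$$
\end{theo}

\begin{remark}
The same conclusion follows for the largest real part of an eigenvalue, which
decides the stability of the system $\dot y=P(X)y$. Theorem \ref{main} also
applies to the boundaries of holes in $\Sigma$. If $\Sigma$ has empty interior,
it gives $\Sigma_N\to\Sigma$ in probability in the Hausdorff distance.
\end{remark}

\begin{remark}
We prove nothing about interior points of $\Sigma$. The exponent $\kappa$ comes
from the {\L}ojasiewicz inequality, and we do not compute it.
\end{remark}

The limit of the spectral radius was known for particular non-normal models.
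For one i.i.d.\ matrix it follows from the upper bound of \cite{BY} and the
circular law \cite{TV}. Variance profiles are treated in \cite{AEK}, with a
nearly optimal rate, and the single ring model in \cite{GZ}. Lower bounds for
several sparse models have appeared recently \cite{CZ,McK,BZ}.

For general polynomials, the closest results concern the empirical eigenvalue
distribution. Its convergence to the Brown measure of $P(x)$ was proved by
Cook, Guionnet and Husson \cite{CGH} for quadratic polynomials in Ginibre
matrices and by Han \cite{H1} in every degree. See \cite{CKMYZ} for GUE
polynomials and \cite{H2} for Wigner and i.i.d.\ entries with bounded densities.
Such theorems produce eigenvalues near the support of the Brown measure.
However, that support can in general be much smaller than the spectrum. For
example, take a block diagonal matrix in which nilpotent Jordan blocks of size
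$n$ fill a fraction about $2^{-n}$ of the space. These matrices converge
strongly to an operator of spectral radius one and Brown measure $\delta_0$,
yet all their eigenvalues vanish. So strong convergence and convergence to the
Brown measure do not together imply Theorem \ref{radius}. To our knowledge the
theorem is new even for Gaussian matrices, and even without a rate.

Our starting point is the method of P\'ech\'e and Soshnikov \cite{PS}. They
bound the norm of a Wigner matrix from below by showing that the trace of a
power $k=N^{c}$ is large with high probability, and not only on average. For
this they estimate its variance by opening two closed paths at a common edge
and gluing them, as in \cite{SS}. For a non-normal matrix the expected trace may
vanish. We therefore use the glued paths in the opposite direction: they bound
the fluctuations from \emph{below}, and it is the fluctuations that make the
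trace large. Mean square lower bounds for traces were used by Jakobson and Naud
\cite{JN} to produce resonances of hyperbolic surfaces. Fluctuations of fixed
traces enter the upper bound of \cite{BCG} for i.i.d.\ matrices.

We work with powers of the resolvent at a point close to $\lambda$. In
Section 2 we show that, in the free limit, the sum over glued paths is not
small for a suitable power. In Section 3 we turn this into a small ball
estimate for the random trace and deduce the theorems.

Throughout, $\Tr$ is the usual trace, $\tr=N^{-1}\Tr$, and
$\|a\|_2^2=\tau(a^*a)$. Constants $C$ may depend on $P$, $\lambda$ and the laws
of the entries, and may change from line to line.

\section{Preliminary lower bound}

Put $x_0=1$ and $X_0=1$. By the linearization trick (see \cite{HT,An}), there
is a pencil
$$L(z)=\sum_{i=0}^dA_i\otimes x_i,\qquad A_i\in M_D(\C),$$
in which only $A_0=A_0(z)$ depends on $z$, and of which $P(x)-z$ is a Schur
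complement. To build it, one repeatedly replaces $p+qs$ and $p+qx_i^{-1}s$ by
$$\begin{pmatrix}p&q\\-s&1\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}p&q\\-s&x_i\end{pmatrix}.$$
The second step removes the adjoints in model (U).

Write $L_N(z)$ for the same pencil evaluated at $X$, and set $G=L^{-1}$ and
$G_N=L_N^{-1}$. Then $L(z)$ is invertible exactly when $z\notin\Sigma$, and
$(P(x)-z)^{-1}$ is a corner of $G(z)$. The same holds at $X$, and
$\det L_N(z)$ is a nonzero constant times $\det(P(X)-z)$.

The derivative of $\log\det L_N$ in the matrix $X_j$ is given by the value at
$X$ of
$$h_j=(\Tr\otimes\id)(A_jG).$$
In terms of paths, $h_j$ is a sum over closed paths opened at an edge of type
$j$. Thus $\tau(h_jh_j^*)$ is a sum over glued pairs. We begin by computing
this sum.

In model (W), consider the following equation for $g\in M_D(\C)$, and the
associated matrix $\cB$:
\begin{equation}\label{eqW}
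\Big(A_0-\sum_{i\ge1}A_igA_i\Big)g=1,\qquad
\cB=\sum_{i\ge1}gA_i\otimes\overline{gA_i}.
\end{equation}
A \emph{cycle} of length $|\gamma|=n$ is a word $\gamma=i_1\dots i_n$ in
$\{1,\dots,d\}$. Its weight is $c_\gamma=\Tr(gA_{i_1}\cdots gA_{i_n})$.

In model (U), the unknown is $g=(g_0,\dots,g_d)$, all indices run over
$\{0,\dots,d\}$, and $\cB$ is a block matrix:
\begin{equation}\label{eqU}
\sum_jA_jg_j=1,\qquad g_jA_jg_i=0\ \ (i\ne j),\qquad
\cB_{il}=\sum_{j\ne i,l}g_iA_j\otimes\overline{g_iA_j}.
\end{equation}
A cycle of length $n$ is a word $\gamma=i_1j_1\dots i_nj_n$ in which cyclically
adjacent letters differ. Its weight is
$c_\gamma=\Tr(g_{i_1}A_{j_1}\cdots g_{i_n}A_{j_n})$.

In both models,
\begin{equation}\label{cycles}
\sum_{|\gamma|=n}|c_\gamma|^2=\Tr\cB^n .
\end{equation}
Let $b$ be the size of $\cB$, and put $\beta=\rho(\cB)$ and $Q=6^b$. Apply
Dirichlet's approximation theorem to the arguments of the eigenvalues of
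$\cB^{n_0}$. It gives a power $q\le Q$ for which all arguments lie in
$[-\pi/3,\pi/3]$. Hence, for each $n_0\ge1$,
\begin{equation}\label{dirichlet}
\Tr\cB^n\ge\beta^n/2\quad\text{for some } n\in[n_0,Qn_0].
\end{equation}

Criteria of the following kind are familiar, see \cite{Le,BC,BBCC,JRR}, and
the commutator argument goes back to \cite{DR}. We include a proof because we
need every component of the resolvent set.

\begin{lemma}\label{inverse}
The pencil $L$ is invertible if and only if \eqref{eqW}, respectively
\eqref{eqU}, has a solution with $\beta<1$. Such a solution is unique. It is
$g=(\id\otimes\tau)G$ in model {\rm(W)}, and $g_i=(\id\otimes\tau)(Gx_i)$ in
model {\rm(U)}. Moreover, in a fixed orthonormal basis of $L^2(\tau)$, the
weights $c_\gamma$ are up to sign distinct coefficients of the family $(h_j)$.
\end{lemma}

\begin{proof}
\emph{Model} (W). Identify $L^2(\tau)$ with the full Fock space, with basis
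$e_w$ indexed by words. Then $x_i=l_i+l_i^*$, where $l_ie_w=e_{iw}$. Let
$R_ie_w=e_{wi}$, and let $\Pi$ be the projection on $e_\emptyset$. One has
$[R_i^*,x_j]=\delta_{ij}\Pi$.

If $L$ is invertible, it follows that $[R_i^*,G]=-G(A_i\otimes\Pi)G$. Apply
this to $e_\emptyset$. The coefficients $G_w\in M_D(\C)$ of $G$ satisfy
$G_{wi}=-G_wA_ig$, where $g=G_\emptyset$. Therefore
\begin{equation}\label{GW}
G_{i_1\dots i_n}=(-1)^ngA_{i_1}g\cdots A_{i_n}g .
\end{equation}
The coefficient of $LG=1$ at $e_\emptyset$ gives \eqref{eqW}. The coefficient
of $h_j$ at $e_w$ is $\pm c_{wj}$. So $\sum_n\Tr\cB^n<\infty$ by
\eqref{cycles}, and $\beta<1$ by \eqref{dirichlet}.

Conversely, let $g$ solve \eqref{eqW} with $\beta<1$. Then $g$ is invertible.
Since $l_i^*l_j=\delta_{ij}$,
$$L=\Big(1+\sum_iA_ig\otimes l_i^*\Big)\,g^{-1}
\Big(1+\sum_igA_i\otimes l_i\Big).$$
The $n$-th power of either sum has squared norm at most
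$C\sum\|gA_{i_1}\cdots gA_{i_n}\|_{HS}^2\le C\|\cB^n\|$, with $C$ depending on
$g$. Both outer factors are thus invertible by Neumann series. These series
give $G_\emptyset=g$.

\emph{Model} (U). Take a black and a white copy of the free group. Join the
black vertex $v$ to the white vertex $x_iv$ by an edge of color $i$, for
$0\le i\le d$. The result is a tree. The operator $L$ maps functions on black
vertices to functions on white ones, with kernel $A_i$ on edges of color $i$.

Suppose that $L$ is invertible. Consider an edge of color $j$, with black end
$q$ and white end $p$, and let $\chi$ be the indicator of the side containing
$p$. The kernel of $\chi L-L\chi$ is $A_j$ at $(p,q)$ and zero elsewhere.
Multiplying by $G$ on both sides gives
\begin{equation}\label{cut}
G(v,p)A_jG(q,w)=(\chi(w)-\chi(v))\,G(v,w).
\end{equation}
Note that $g_i=G(v,x_iv)$. Taking $v=q$ and $w=x_iq$ with $i\ne j$ in
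\eqref{cut}, we get $g_jA_jg_i=0$. The diagonal of $LG=1$ gives
$\sum_jA_jg_j=1$. If the path from $v$ to $w$ has colors $i_0,\dots,i_{2n}$,
then \eqref{cut} and induction give
\begin{equation}\label{GU}
G(v,w)=(-1)^ng_{i_0}A_{i_1}g_{i_2}\cdots A_{i_{2n-1}}g_{i_{2n}} .
\end{equation}
This is the coefficient of $G$ at the group element
$x_{i_0}^{-1}x_{i_1}\cdots x_{i_{2n}}^{-1}$. Hence $\pm c_\gamma$ is the
coefficient of $h_{j_n}$ at the path $i_1j_1\dots i_n$, and $\beta<1$ follows
as before.

Conversely, given a solution with $\beta<1$, define $G$ by \eqref{GU}. The part
of order $n$ has squared $L^2$ norm at most $C\|\cB^n\|$. By Haagerup's
inequality \cite{Ha}, an element $a$ supported on words of length at most $n$
satisfies $\|a\|\le C(n+1)^2\|a\|_2$. So the series converges in norm. The
diagonal of $LG$ equals $1$. For white vertices $w'\ne w$, let $v$ be the
neighbor of $w'$ in the direction of $w$, joined to it by the color $j$. Then
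$$(LG)(w',w)=\Big(1-\sum_{i\ne j}A_ig_i\Big)A_jG(v,w)=A_jg_jA_jG(v,w)=0,$$
because $G(v,w)$ begins with some $g_i$, $i\neq j$. Thus $LG=1$. In an algebra
with a faithful trace, a right inverse is an inverse.
\end{proof}

In model (W) we make one modification. Let
$L^T=A_0^T\otimes1+\sum_{i\ge1}\epsilon_i^2A_i^T\otimes x_i$. Its value at $X$
is the transpose of $L_N$. By Lemma \ref{inverse}, it is invertible exactly
when $L$ is, and the corresponding solution is $g^T$. \emph{From now on, in
model {\rm(W)}, we replace $L$ by $L\oplus L^T$.} This doubles the multiplicity
of each zero of $\det L_N$.

The functions $g(z)$ and $c_\gamma(z)$ are holomorphic outside $\Sigma$. We
next describe their behavior at the boundary. We use standard facts of
semi-algebraic geometry \cite[Chapter 2]{BCR}. Among them is the
{\L}ojasiewicz inequality: if $f_1,f_2$ are continuous semi-algebraic functions
on a compact semi-algebraic set and $f_1^{-1}(0)\subset f_2^{-1}(0)$, then
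$|f_2|^C\le C|f_1|$.

\begin{lemma}\label{loj}
The set $\Sigma$ is semi-algebraic. There is a finite set $F\subset\Sigma$ such
that $\beta(z)\to1$ when $z\notin\Sigma$ tends to a point of
$\partial\Sigma\setminus F$. On any bounded part of $\C\setminus\Sigma$, each
of the functions
$$\dist(z,\Sigma),\qquad \|G(z)\|^{-1},\qquad
\omega(z)=\min\{1,\dist(z,F)\}\,(1-\beta(z))$$
is bounded below by a positive constant times a power of any other.
\end{lemma}

\begin{proof}
By Lemma \ref{inverse}, the graph of $g$ is defined by polynomial equations and
the condition $\beta<1$, so it is semi-algebraic. Its projection
$\C\setminus\Sigma$ is therefore semi-algebraic and has finitely many
components.

On a horizontal segment in a component, each entry of $g$ is a semi-algebraic
function of one real variable. It thus satisfies a nontrivial polynomial
equation over $\C[z]$, which extends to the whole component by analyticity. Let
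$F$ consist of the points of $\Sigma$ at which the leading coefficient of one
of these finitely many equations vanishes.

Then $g$ is bounded near each $z_*\in\partial\Sigma\setminus F$. If $\beta$ did
not tend to $1$ at $z_*$, a limit point of $g$ would be a solution at $z_*$
with $\beta<1$. This contradicts Lemma \ref{inverse}.

The number $\|G(z)\|^{-1}$ is the least $t\ge0$ for which $L(z)^*L(z)-t^2$ is
not invertible. Linearizing this polynomial and applying Lemma \ref{inverse},
we see that it is a semi-algebraic function of $z$. Extended by zero on
$\Sigma$, all three functions are continuous and semi-algebraic, and they
vanish exactly on $\Sigma$. The {\L}ojasiewicz inequality completes the proof.
\end{proof}

Now take $z_0\notin\Sigma$ such that
\begin{equation}\label{z0}
r:=\dist(z_0,\Sigma)\le\tfrac12\dist(z_0,F).
\end{equation}
For $f$ holomorphic near $z_0$, let $[f]_k$ be the coefficient of $\zeta^k$ in
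$f(z_0+r\zeta)$. Set
$$\sigma_k^2=\sum_{|\gamma|\ge3}\big|[c_\gamma]_k\big|^2 .$$
The next bound says that the glued paths cannot cancel for all large powers.

\begin{prop}\label{variance}
There is a constant $C$ such that, if \eqref{z0} holds and $r$ is small enough,
then $\sigma_k\ge r^C$ for some $k\in[r^{-1},r^{-C}]$.
\end{prop}

\begin{proof}
Consider the vector-valued function $c^{(n)}=(c_\gamma)_{|\gamma|=n}$ of the
variable $\zeta$, $|\zeta|<1$. By \eqref{cycles},
$\|c^{(n)}\|^2\le b\beta^n\le b$. In particular all its Taylor coefficients
have norm at most $\sqrt b$.

On the disc $|\zeta|\le1-r$ the distance to $\Sigma$ is at least $r^2$. Lemma
\ref{loj} gives $\beta\le1-r^{C_1}$ there. Let $n_0=\lceil r^{-C_1-1}\rceil$.
For $n\ge n_0$ we have $\|c^{(n)}\|\le\sqrt b\,e^{-1/(2r)}$ on this disc.
Cauchy's estimate then yields
\begin{equation}\label{low}
\sum_{k<1/r}\|[c^{(n)}]_k\|\le4(1+1/r)\sqrt b\,e^{-1/(2r)}\le1/10 .
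\end{equation}

Move from $z_0$ along the radius towards a nearest point of $\Sigma$. By
\eqref{z0} that point is not in $F$, so $\beta$ tends to $1$. At some point
$z_1=z_0+r\zeta_1$ of the radius we therefore have $\beta=1-1/(2Qn_0)$. By
\eqref{cycles} and \eqref{dirichlet}, there is $n\in[n_0,Qn_0]$ with
$$\|c^{(n)}(\zeta_1)\|\ge1/2 .$$

Since $\dist(z_1,F)\ge r$, we have $\omega(z_1)\ge r/(2Qn_0)$. Lemma \ref{loj}
gives $1-|\zeta_1|\ge\dist(z_1,\Sigma)\ge r^{C_2}$. Hence the terms with
$k>r^{-C_2-1}$ contribute at most $\sqrt b\,r^{-C_2}e^{-1/r}\le1/10$ to the
Taylor series of $c^{(n)}(\zeta_1)$. In view of \eqref{low}, the terms with
$r^{-1}\le k\le r^{-C_2-1}$ contribute at least $3/10$. One of them has
$\|[c^{(n)}]_k\|\ge\frac3{10}r^{C_2+1}$, and $\sigma_k$ is at least this large.
\end{proof}

\section{Small ball estimate for traces}

Let $z_0=z_0(N)$ satisfy \eqref{z0} with $r=N^{-\kappa}$, and let $k=k(N)$ be
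given by Proposition \ref{variance}. Define $t_k=-k[\log\det L_N]_k$. Up to a
factor $2$ in model (W),
\begin{equation}\label{tk}
t_k=\Tr\big(r(P(X)-z_0)^{-1}\big)^k .
\end{equation}
We set $t_k=\infty$ if $z_0\in\Sigma_N$. The following estimate plays the role
that the law of large numbers has in \cite{PS}.

\begin{prop}\label{smallball}
If $\kappa>0$ is small enough, then $\PP(|t_k|\le N^{-3})\to0$.
\end{prop}

Its proof uses three lemmas, which are proved in Subsection 3.2. The first is a
quantitative form of strong convergence.

\begin{lemma}\label{outliers}
Fix a disc in $\C$. There is an event $\Omega_N$ of high probability on which
$\max_i\|X_i\|\le3$, and on which $\|G_N(z)\|\le2\|G(z)\|$ for every $z$ in the
disc with $\|G(z)\|\le N^{1/25}$.
\end{lemma}

\begin{lemma}\label{rate}
Let $Y$ be a polynomial of degree one in the variables and their adjoints, with
bounded matrix coefficients of a fixed size. Suppose that
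$\|Y(x)^{-1}\|\le\Lambda$, where $\Lambda\ge2$. Let $\mathcal A$ be the event
$\|Y(X)^{-1}\|\le\Lambda$. Then
$$\E\Big[1_{\mathcal A}\big\|(\id\otimes\tr)Y(X)^{-1}
-(\id\otimes\tau)Y(x)^{-1}\big\|^2\Big]\le C\Lambda^CN^{-1/6}.$$
In model {\rm(W)}, the same holds with $(\id\otimes\tr)Y(X)^{-1}$ replaced by
any diagonal block $(Y(X)^{-1})_{vv}$, $1\le v\le N$.
\end{lemma}

\begin{lemma}\label{quadratic}
Let $\xi=(\xi_1,\dots,\xi_n)$ consist of i.i.d.\ centered vectors in $\R^d$,
with a fixed law of identity covariance and finite fourth moment. Let $M=M^T$
be a complex matrix with $d\times d$ blocks $M_{uv}$, and put
$H^2=\sum_{u\ne v}\|M_{uv}\|_{HS}^2$. Then
$$\sup_{t\in\C}\PP(|\xi^TM\xi-t|\le\delta)\to0\quad\text{as}\quad
(\|M\|+\delta)/H\to0,$$
uniformly in $n$ and $M$.
\end{lemma}

Granting these statements, we prove the theorems. On $\Omega_N$, the set
$\Sigma_N$ lies in a fixed disc. Lemmas \ref{loj} and \ref{outliers} show that,
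for some $\kappa_0>0$, with high probability
\begin{equation}\label{upper}
\dist(\mu,\Sigma)\le N^{-\kappa_0}\quad\text{for all }\mu\in\Sigma_N .
\end{equation}

Suppose first that $\lambda$ is isolated in $\Sigma$, and take a small fixed
circle around it. The Riesz idempotent of $P(x)$ for this circle is nonzero. It
is similar to a projection, so its trace is positive. By Lemmas \ref{outliers}
and \ref{rate}, the normalized trace of the corresponding idempotent of $P(X)$
converges to it in probability. Thus, with high probability, the circle
encloses an eigenvalue. By \eqref{upper}, that eigenvalue is within
$N^{-\kappa_0}$ of $\lambda$.

Suppose now that $\lambda\in\partial\Sigma$ is not isolated in $\Sigma$. Every
punctured disc around $\lambda$ meets both $\Sigma$ and its complement, and
hence meets $\partial\Sigma$. So $\lambda$ is a limit of points of
$\partial\Sigma\setminus F$. It therefore lies in the closure of the
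semi-algebraic set of points $z_0\notin\Sigma$ that satisfy \eqref{z0}.

By the curve selection lemma, there is a continuous semi-algebraic arc that
ends at $\lambda$ and otherwise lies in this set. On the arc, the
{\L}ojasiewicz inequality gives $|z_0-\lambda|^C\le C\dist(z_0,\Sigma)$. Choose
$z_0$ on it with $r=N^{-\kappa}$. If $P(X)$ has no eigenvalue within $2r$ of
$z_0$, then \eqref{tk} and $k\ge N^\kappa$ give
$$|t_k|\le2mN\,2^{-k}<N^{-3}.$$
By Proposition \ref{smallball}, this has vanishing probability. Hence, with
high probability,
$$\dist(\lambda,\Sigma_N)\le2N^{-\kappa}+CN^{-\kappa/C}.$$
This proves Theorem \ref{main}. Theorem \ref{radius} follows from it and
\eqref{upper}.

\subsection{The proof of Proposition \ref{smallball}}

We write $O^*(N^{-a})$ for a quantity that is bounded by $r^{-C}N^{-a}$ with
high probability, where $C$ does not depend on $\kappa$. Only finitely many
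such constants occur. We take $\kappa$ so small that $r^{-C}\le N^{1/1000}$ for
all of them.

On the disc $\mathbb D=\{z_0+r\zeta:|\zeta|\le1-1/(2k)\}$, Lemma \ref{loj}
gives $\|G\|\le r^{-C}$. The same bound holds for $G_N$ on $\Omega_N$. Taylor
coefficients will be computed by Cauchy's formula on the circle
$|\zeta|=1-1/k$, where $|\zeta|^{-k}\le4$.

For $z,w\in\mathbb D$ and a matrix unit $E\in M_D(\C)$, apply Lemma \ref{rate}
to
$$Y=\begin{pmatrix}L(z)&-E\\0&L(w)^*\end{pmatrix}.$$
The upper right block of $Y^{-1}$ is $G(z)EG(w)^*$. Now let $f(z)$ be a linear
combination of the $D^2$ entries of $G(z)$, with deterministic holomorphic
coefficients bounded by $r^{-C}$ on $\mathbb D$. Let $f_N(z)$ be the same
combination of the entries of $G_N(z)$. Integrating in $z$ and $w$ and using
Markov's inequality, we obtain
\begin{equation}\label{glue}
\tr\big([f_N]_k[f_N]_k^*\big)=\|[f]_k\|_2^2+O^*(N^{-1/12}).
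\end{equation}
In model (W), the last statement of Lemma \ref{rate} also gives
\begin{equation}\label{diag}
\frac1N\sum_v\big|([f_N]_k)_{vv}\big|^2=|\tau([f]_k)|^2+O^*(N^{-1/12}).
\end{equation}

\paragraph{Model (U).}
From $LG=1$ we get $\sum_{j=0}^dx_jh_j=D$, so
$[h_0]_k=-\sum_{j\ge1}x_j[h_j]_k$. By Lemma \ref{inverse},
$$\sigma_k^2\le\sum_{j=0}^d\|[h_j]_k\|_2^2
\le(d+1)\sum_{j=1}^d\|[h_j]_k\|_2^2 .$$
Let $W_1,\dots,W_d$ be independent GUE matrices with entries of variance $1/N$,
independent of $X$. For each $\theta$, the tuple $(e^{\ii\theta W_j}X_j)_j$ has
the law of $X$. Let $t_k(\theta)$ be the corresponding value of $t_k$. Then
$$t_k'(0)=-\ii k\sum_{j\ge1}\Tr\big(X_j[h_{j,N}]_kW_j\big).$$

Given $X$, this is a centered Gaussian variable with second absolute moment
$k^2\sum_j\tr([h_{j,N}]_k[h_{j,N}]_k^*)$. By \eqref{glue} and Proposition
\ref{variance}, this moment is at least $r^C$ with high probability. Hence
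$|t_k'(0)|\ge r^{C}$ with high probability, for a larger $C$.

With high probability $\|W_j\|\le3$ for all $j$. The bound on $G_N$ then
persists for $0\le\theta\le N^{-2}$, and Cauchy's formula gives
$|t_k''(\theta)|\le r^{-C}N$ on this interval. Consequently, on an event of
high probability,
$$|t_k(\theta)-t_k(\theta')|\ge N^{-1/2}|\theta-\theta'|,\qquad
0\le\theta,\theta'\le N^{-2}.$$
On that event, the set where $|t_k(\theta)|\le N^{-3}$ occupies a fraction at
most $2N^{-1/2}$ of the interval. All the $t_k(\theta)$ have the same law, so
Fubini's theorem finishes the proof.

\paragraph{Model (W).}
Here we use the randomness of a single row. Let $X'$ be obtained by deleting
the last row and column of each $X_i$, and let $L'_N$ and $G'_N$ be the
corresponding pencil and its inverse. The preceding estimates hold for $X'$,
since the change of normalization perturbs the coefficients by $O(1/N)$. Let
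$\mathbf x_i=N^{-1/2}\epsilon_i(\xi^i_{uN})_{u<N}$ be the last column of $X_i$
without its diagonal entry. Schur's formula gives $\det L_N=\det L'_N\det S$,
where
$$S=A_0+\sum_{i\ge1}(X_i)_{NN}A_i
-\sum_{i,j\ge1}A_i\,(1\otimes\mathbf x_i)^*G_N'(1\otimes\mathbf x_j)\,A_j .$$
The conditional mean of $S$ given $X'$ is
$$S_0=A_0-\sum_{i\ge1}A_i\Big(\frac1N\sum_{v<N}(G'_N)_{vv}\Big)A_i .$$

By Lemma \ref{rate} and \eqref{eqW}, $S_0=g^{-1}+O^*(N^{-1/12})$. The variance
of $\mathbf x_i^*B\mathbf x_j$ is at most $C\|B\|^2/N$ for a fixed matrix $B$,
so $S-S_0=O^*(N^{-1/2})$. Both estimates hold in mean square at each point of
$\mathbb D$, on the event of Lemma \ref{outliers} for $X'$. By Cauchy's
formula they hold uniformly for $|\zeta|\le1-1/k$, at the cost of a factor
$Ck\le r^{-C}$. On that disc, therefore,
\begin{equation}\label{expand}
\log\det S=\log\det S_0+\Tr\big(g(S-S_0)\big)+O^*(N^{-7/12}).
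\end{equation}

Put $f_{ij}=(\Tr\otimes\id)(gA_iGA_j)$, and let $f'_{ij}$ be the same
expression with $G'_N$ in place of $G$. Let $\xi=(\xi^i_{uN})$, and let $M$ be
the matrix with entries
$$M_{(u,i),(v,j)}=\bar\epsilon_i\epsilon_j\,([f'_{ij}]_k)_{uv}.$$
Taking the $k$-th coefficient in \eqref{expand}, we find
\begin{equation}\label{form}
t_k/k=N^{-1}\xi^TM\xi+Z+O^*(N^{-7/12}),
\end{equation}
where $Z$ depends only on $X'$ and the entries $(X_i)_{NN}$.

The matrix $M$ is symmetric. Indeed, our pencil is the direct sum of a pencil
and its transpose. If the first summand contributes $\varphi_{ij}$ to
$f'_{ij}$, the second contributes $\epsilon_i^2\epsilon_j^2\varphi_{ji}^T$, and
$\epsilon_i^2\epsilon_j^2\bar\epsilon_i\epsilon_j=\bar\epsilon_j\epsilon_i$.
Also $\|M\|=O^*(1)$.

By \eqref{GW}, the coefficient of $f_{ij}$ at $e_w$ is $\pm c_{iwj}$. It
follows that
$$\sum_{i,j}\Big(\|[f_{ij}]_k\|_2^2-|\tau([f_{ij}]_k)|^2\Big)=\sigma_k^2 .$$
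Subtracting \eqref{diag} from \eqref{glue}, we see that the quantity $H$ of
Lemma \ref{quadratic} satisfies
$$H^2/N=\sigma_k^2+O^*(N^{-1/12}).$$
Thus $H\ge r^CN^{1/2}$ with high probability.

By \eqref{form}, outside an event of vanishing probability, $|t_k|\le N^{-3}$
implies $|\xi^TM\xi+NZ|\le r^{-C}N^{5/12}$. This bound and $\|M\|$ are both
$o(H)$. Condition on $X'$ and the entries $(X_i)_{NN}$, and apply Lemma
\ref{quadratic}. The proposition follows. \qed

\subsection{The proofs of the lemmas}

We use three published estimates.

\smallskip
(a) \cite{BBvH,BvH} Let $Z=Z_0+\sum_eZ_e$ be an $n\times n$ Hermitian matrix,
where $Z_0$ is deterministic and the $Z_e$ are independent, centered and
Hermitian, with $\|Z_e\|\le R$. Let $\sigma^2=\|\E(Z-Z_0)^2\|$, and let $v^2$
be the norm of the covariance matrix of the entries of $Z$. Let $Z_{\rm free}$
be the matrix-valued semicircular element with the mean and covariance of $Z$.
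With probability at least $1-2ne^{-t}$, each eigenvalue of $Z$ lies within
$$C\big(v^{1/2}\sigma^{1/2}(\log n)^{3/4}+vt^{1/2}
+R^{1/3}\sigma^{2/3}t^{2/3}+Rt\big)$$
of $\spec Z_{\rm free}$.

\smallskip
(b) \cite[Theorem 1.1]{Pa} In model (U), let $K$ be a self-adjoint polynomial
of fixed degree, with bounded matrix coefficients of a fixed size. Then
$$\big|\E(\Tr\otimes\tr)f(K(X))-(\Tr\otimes\tau)f(K(x))\big|
\le CN^{-2}(\log N)^2\|f\|_{C^7}.$$
Moreover, by concentration on the unitary group \cite{MM}, the variance of
$(\Tr\otimes\tr)f(K(X))$ is at most $CN^{-2}\|f'\|_\infty^2$.

\smallskip
(c) \cite{HRS} If the matrices $B_i$ are Hermitian and
$\operatorname{Im}B<0$, then $\gamma^{-1}=B-\sum_iB_i\gamma B_i$ has exactly one
solution with $\operatorname{Im}\gamma>0$. By Lemma \ref{inverse}, it is
$(\id\otimes\tau)(B+\sum_iB_i\otimes x_i)^{-1}$, with semicircular $x_i$.

\begin{proof}[Proof of Lemma \ref{outliers}]
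Let $K$ be self-adjoint of degree one, with bounded coefficients. We claim
that, with probability $1-O(N^{-1/2})$, the spectrum of $K(X)$ lies within
$N^{-1/20}$ of that of $K(x)$.

In model (U), apply (b) to a nonnegative function that vanishes on
$\spec K(x)$, equals $1$ at distance at least $N^{-1/20}$ from it, and has
$\|f\|_{C^7}\le CN^{7/20}$. The expected number of eigenvalues at such a
distance is $O(N^{-1/2})$.

In model (W), truncate the vectors $\xi_{uv}$ at $N^{1/100}$ and recenter them.
With probability $1-O(N^{-10})$, this changes $X$ by $O(N^{-10})$. Apply (a)
with
$$\sigma=O(1),\qquad v=O(N^{-1/2}),\qquad R=O(N^{-0.49}),\qquad t=3\log N.$$
The matrix $\E X_iX_j$ is the scalar $\delta_{ij}+O(1/N)$. So the free model of
$X$ is a semicircular family with this covariance, and can be realized within
$O(1/N)$ of $x$ in norm. This proves the claim.

Apply the claim to each $x_i$ in model (W), and in both models to
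$\bigl(\begin{smallmatrix}0&L(z)\\L(z)^*&0\end{smallmatrix}\bigr)$ for $z$ in a
net of mesh $N^{-1/20}$. The net has $O(N^{1/10})$ points, and the least
singular value is Lipschitz in $z$. With high probability we get
$\|G_N(z)\|^{-1}\ge\|G(z)\|^{-1}-CN^{-1/20}$ throughout the disc, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rate}]
\emph{Model} (U). We may assume $\Lambda\le N^{1/4}$, since otherwise the bound
is trivial. Let $B$ be a matrix unit or $\ii$ times a matrix unit, and put
$$\psi_N(t)=\tfrac12(\Tr\otimes\tr)f\big((Y(X)+tB)^*(Y(X)+tB)\big).$$
Here $f=\log$ on $[1/(4\Lambda^2),C]$ and $\|f\|_{C^7}\le C\Lambda^C$. Define
$\psi$ in the same way from $x$ and $\tau$. On $\mathcal A$,
$$\psi_N'(0)=\operatorname{Re}\Tr\big(B\,(\id\otimes\tr)Y(X)^{-1}\big),\qquad
|\psi_N''(t)|\le C\Lambda^2\quad(0\le t\le N^{-1/2}),$$
and likewise for $\psi$. By (b), $\psi_N(t)-\psi(t)$ has $L^2$ norm at most
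$C\Lambda^C/N$. Comparing difference quotients with step $N^{-1/2}$ bounds the
$L^2$ norm of $1_{\mathcal A}(\psi_N'(0)-\psi'(0))$ by $C\Lambda^CN^{-1/2}$.

\emph{Model} (W). Passing to
$\bigl(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\bigr)$, we may assume
that $Y=B_0+\sum_iB_i\otimes x_i$ has Hermitian coefficients. Put
$$\eta=N^{-1/12},\qquad B=B_0-\ii\eta,\qquad \Gamma=(Y(X)-\ii\eta)^{-1},$$
$$\gamma_N=(\id\otimes\tr)\Gamma,\qquad
\gamma'=\Big(B-\sum_iB_i\gamma_NB_i\Big)^{-1},\qquad
\gamma=(\id\otimes\tau)(Y(x)-\ii\eta)^{-1}.$$
The matrices $\Gamma,\gamma_N,\gamma',\gamma$ have norm at most $1/\eta$ and
positive imaginary part.

Schur's formula gives $\Gamma_{vv}^{-1}=(\gamma')^{-1}+e_v$, where $e_v$ has
$L^2$ norm at most $CN^{-1/2}\eta^{-1}$. Here we use the variance bound for
quadratic forms, and the fact that removing one site changes $\Gamma$ by a
matrix of bounded rank. Thus $\Gamma_{vv}-\gamma'$, and by averaging
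$\gamma_N-\gamma'$, have $L^2$ norm at most $CN^{-1/2}\eta^{-3}$.

The matrix $\gamma'$ solves the equation in (c) with $B$ replaced by
$B'=B+\sum_iB_i(\gamma'-\gamma_N)B_i$. If $\|B'-B\|\le\eta/2$, then (c) and the
resolvent identity give
$$\|\gamma'-\gamma\|\le4\eta^{-2}\|B'-B\|.$$
If $\|B'-B\|>\eta/2$, the same inequality is trivial. So $\Gamma_{vv}-\gamma$
has $L^2$ norm at most $CN^{-1/2}\eta^{-5}=CN^{-1/12}$. On $\mathcal A$,
removing $\ii\eta$ changes either inverse by at most $\eta\Lambda^2$. This
proves the bound for each $v$, and hence for the average.
\end{proof}

\begin{proof}[Proof of Lemma \ref{quadratic}]
By passing to the real or imaginary part, we may assume that $M$ is real.
Averaging over partitions of $\{1,\dots,n\}$ into two sets, choose $I,J$ with
$\|M_{IJ}\|_{HS}^2\ge H^2/4$. Let $\xi'$ be an independent copy of $\xi$. Put
$\alpha=\xi-\xi'$ and $y=M_{IJ}\alpha_J$.

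We decouple as in \cite{CTV}. By two applications of the Cauchy--Schwarz
inequality, the event in question holds at all four points $(\xi_I,\xi_J)$,
$(\xi'_I,\xi_J)$, $(\xi_I,\xi'_J)$, $(\xi'_I,\xi'_J)$ with probability at least
the fourth power of its own probability. The alternating sum of the four values
of the form is $2\alpha_I^Ty$. Hence
$$\PP(|\xi^TM\xi-t|\le\delta)^4\le\PP(|\alpha_I^Ty|\le2\delta).$$

The fourth moment assumption gives
$$\E\|y\|^2\ge H^2/2,\qquad
\operatorname{Var}\|y\|^2+\E\sum_ay_a^4\le C\|M\|^2H^2 .$$
So $\|y\|\ge H/2$ and $\|y\|_\infty=o(H)$ with probability $1-o(1)$. Given $y$,
the Berry--Esseen theorem bounds the probability of
$|\alpha_I^Ty|\le2\delta$ by $C(\delta+\|y\|_\infty)/\|y\|$, which tends to
zero.
\end{proof}

\end{document}
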